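\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sC}{\mathsf C}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{alg}[thm]{Algorithm}
\newtheorem{exm}[thm]{Example}
\numberwithin{equation}{section}

\title[Typical affine interval exchanges]{Almost every affine interval exchange is Morse--Smale}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the dynamics of a random affine interval exchange. First, we prove that
Lebesgue almost every irreducible affine exchange of three or more intervals is
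Morse--Smale. Second, we prove a version for maps with gaps in the domain and in the
image. Finally, we deduce that almost every piecewise affine circle homeomorphism with
two or more break points has a rational rotation number, which extends a theorem of
Ghazouani for two break points. The proofs turn Rauzy's algorithm into an area-preserving
scissor congruence and bound the volume available to its runs.
\end{abstract}

\maketitle

\section{Introduction}

The word ``typical'' has two meanings in one-dimensional dynamics, and they often
disagree. A topologically typical circle diffeomorphism is Morse--Smale: every orbit
converges to one of finitely many hyperbolic cycles. Yet in smooth families the irrational
rotation numbers usually occupy a set of positive measure, by the work of Arnold and
Herman (see~\cite{H}). For maps with singularities the picture can change again
(see e.g.~\cite{KV,Kh}).

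\medskip

Affine interval exchanges are a natural finite dimensional setting for this question on
surfaces of arbitrary genus. When all slopes equal~$1$, almost every irreducible exchange
is minimal~\cite{Ke}. With other slopes one also finds attracting cycles, wandering
intervals and invariant Cantor sets~\cite{CG,MMY}, and such maps model the
renormalization of nonlinear exchanges~\cite{GU}. Liousse proved in 1995 that the
Morse--Smale behavior is topologically typical for transversely affine
foliations~\cite{L}. It has been conjectured to be typical in measure as well;
see~\cite{BFG,G1,G2} for this problem and its variants.

\medskip

To our knowledge, the measure statement was known only in small or special families.
Ghazouani proved it for dilation tori with two singularities, and for piecewise affine
circle homeomorphisms with two break points~\cite{G1}. Boulanger, Fougeron and Ghazouani
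treated a one-parameter family in genus two~\cite{BFG}, and one-holed tori are studied
in~\cite{BG}. In arbitrary genus, Boulanger, Ghazouani and Tahar showed that the
directions of closed leaves are dense on every closed dilation surface~\cite{BGT}.

\medskip

In this paper we prove the conjecture for affine exchanges with any irreducible
permutation of $d\ge 3$ intervals (Theorem~\ref{ms}). It is false for $d=2$. The proof
goes through a more general result on partially defined maps (Theorem~\ref{gaps}). We
also settle the case of piecewise affine circle homeomorphisms with any number of break
points (Theorem~\ref{circle}). These form a null set of affine exchanges and need a
further argument.

\medskip

Our approach has a parallel in the analysis of O'Hara's algorithm by Konvalinka and
Pak~\cite[Theorem~3.2 and Lemma~4.1]{KP}. They view a subtractive algorithm of Euclid
type as a scissor congruence with a conserved quantity, and they prove termination by
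packing: the successive positions are separated, and a level set of the conserved
quantity has room for only finitely many. We give a similar argument for Rauzy's
algorithm~\cite{R}, although we use no theorem of~\cite{KP}. We attach to an exchange a
polygon whose sides are paired by the maps $(z,y)\mapsto(\rho z,y/\rho)$, where $\rho$
runs over the slopes. The algorithm then cuts and pastes triangles and conserves area.
The successive images of a suitable set of inputs are disjoint and have equal volume,
while degenerate polygons of bounded area take up very little volume. So a typical run
cannot degenerate, and this forces it to find a cycle.

\medskip

For slopes equal to~$1$ these polygons come from the work of Masur and Veech~\cite{M,V},
and the moments at which we inspect them are those of Zorich~\cite{Z}. The use of Rauzy's
algorithm to find periodic orbits almost surely goes back to Nogueira's theorem on
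exchanges with flips~\cite{N}. What we add is the area-preserving pairing, in place of
the dilations used in~\cite{BFG,G1}, and a volume bound in which the slopes vary along
with the lengths.

\medskip

Section~\ref{defs} introduces the algorithm and the polygons. The results are stated in
Section~\ref{main} and proved in Section~\ref{proofs}, except for the application to the
circle, which occupies Section~\ref{appl}. Section~\ref{final} discusses the limits of
the method.

\section{Definitions and background}\label{defs}

\subsection{Affine exchanges}

A \emph{scheme} on $d\ge1$ \emph{letters} is a pair of lists, the \emph{top row} and the
\emph{bottom row}. Each row contains every letter once, and may contain other entries
called \emph{gaps}. A gap belongs to one row only, and no two gaps are adjacent. A
\emph{common prefix} is a set of letters which precede all other letters in both rows.
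The scheme is \emph{irreducible} if it has no nonempty proper common prefix. For $d\ge2$
the rows of an irreducible scheme have different first letters and different last letters.

An \emph{exchange} is a scheme together with positive lengths $\lambda_e$ of the top
entries and $\lambda'_e$ of the bottom entries, such that both rows have the same total
length~$L$. The exchanges with a given scheme form an open cone in a hyperplane. The words
``null'' and ``almost every'' refer to the Lebesgue measure on this cone.

Laying the entries side by side gives open intervals $I_e,I'_e\subset(0,L)$. For a
letter~$\alpha$, let $T_\alpha\colon\R\to\R$ be the increasing affine map which takes
$I_\alpha$ onto $I'_\alpha$. Its \emph{slope} is
$\rho_\alpha=\lambda'_\alpha/\lambda_\alpha$, and we set $\omega_\alpha=\log\rho_\alpha$.
The exchange acts as the map $T$ which equals $T_\alpha$ on $I_\alpha$ and is undefined
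elsewhere. For a word $u=\alpha_1\cdots\alpha_n$, write
$T_u=T_{\alpha_n}\circ\cdots\circ T_{\alpha_1}$ and
$\omega(u)=\omega_{\alpha_1}+\ldots+\omega_{\alpha_n}$. Reversing both rows gives the
\emph{mirror image} of~$T$.

An \emph{itinerary} is the sequence of letters visited by an infinite forward orbit. We
call $T$ \emph{wild} if some itinerary is not eventually periodic, and \emph{full} if
some itinerary contains every letter infinitely often.

An exchange without gaps is an \emph{affine interval exchange}. It extends by right
continuity to a bijection of $[0,L)$. We call it \emph{Morse--Smale} if this bijection
has the following properties:
\begin{enumerate}
\item[(i)] there are finitely many periodic orbits, they avoid the endpoints of the
intervals, and their multipliers differ from~$1$;
\item[(ii)] every forward orbit and every backward orbit converges to a periodic orbit;
\item[(iii)] no forward orbit of a discontinuity of $T^{-1}$ meets a discontinuity of~$T$.
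\end{enumerate}

\begin{exm}\label{three}
Take the rows $\sA\sB\sC$ and $\sC\sB\sA$, with top lengths $1,4,1$ and bottom lengths
$2,2,2$. The point $3$ is fixed and attracting, the orbit $\{2/3,16/3\}$ is repelling, and
all other orbits go from the second to the first. This exchange is Morse--Smale.\qed
\end{exm}

\begin{exm}[see~\cite{B}]\label{swap}
The \emph{swap} is the scheme with rows $\sA\sB$ and $\sB\sA$. If $\rho_\sA\ne\rho_\sB$,
then both branches fix the point $z_0=L\rho_\sB/(\rho_\sB-\rho_\sA)\notin[0,L]$. In the
coordinate $\log|z-z_0|$ they are translations by $\omega_\sA$ and $\omega_\sB$. So $T$
is conjugate to the rotation by $\omega_\sA/(\omega_\sA-\omega_\sB)$, and almost every
exchange with this scheme is wild.\qed
\end{exm}

\subsection{Rauzy's algorithm}\label{rauzy}

\begin{alg}\label{algo} (Rauzy's algorithm with gaps)
\begin{itemize}
\item[] \texttt{Input:} an irreducible exchange with $d\ge2$
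\item[] \texttt{While:} the two last entries differ in length, and the longer is a letter
 \begin{itemize}
 \item[] \texttt{Set:} $\alpha\leftarrow$ the longer entry, $f\leftarrow$ the shorter
 entry, $a\leftarrow$ its length
 \item[] \texttt{Do:} if $\alpha$ ends the top row, set
 $\lambda_\alpha\leftarrow\lambda_\alpha-a$ and
 $\lambda'_\alpha\leftarrow\lambda'_\alpha-\rho_\alpha a$, and move $f$ within the bottom
 row to the place directly after $\alpha$, with length $\rho_\alpha a$; otherwise do the
 same with the rows interchanged and $\rho_\alpha$ inverted
 \item[] \texttt{Stop:} if two gaps have become adjacent
 \end{itemize}
\end{itemize}
\end{alg}

We say that $\alpha$ \emph{wins} and $f$ \emph{loses}. The step is a \emph{top step} or a
\emph{bottom step} according to the row which $\alpha$ ends. The exchange after $n$ steps
is the \emph{stage} $T^{(n)}$. A stage with $n\ge1$ is a \emph{switch} if steps $n$ and
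$n+1$ have different types. We divide a run into consecutive \emph{rounds}, each ending
as soon as every letter has won in it. We call $T$ \emph{complete} if it has infinitely
many rounds, that is, if every letter wins infinitely often. In Example~\ref{three} the
letter $\sA$ wins once and then $\sB$ wins forever.

A step preserves irreducibility. Indeed, a proper common prefix of the new scheme omits
the winner, and nothing has moved to the left of the winner. A step is also a
diffeomorphism between open sets of lengths, so preimages of null sets are null. We use
this without further mention.

Each stage is the first return map of the previous one to a shorter initial interval, and
every infinite orbit is in that interval at time $0$ or~$1$. Attach to each letter
$\beta$ a word $u_n(\beta)$, starting with $u_0(\beta)=\beta$. When a letter $\beta$
loses to $\alpha$, its word becomes $u_n(\beta)u_n(\alpha)$ in a top step and
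$u_n(\alpha)u_n(\beta)$ in a bottom step. Other words do not change. The branch $\beta$
of $T^{(n)}$ is then $T_{u_n(\beta)}$. Once an infinite orbit of $T$ has entered the
interval of $T^{(n)}$, its itinerary is obtained from an itinerary of $T^{(n)}$ by
substituting these words. In particular, all stages of a wild exchange are wild, and $T$
has a periodic orbit if and only if $T^{(n)}$ has one.

\subsection{Polygons and scissor congruence}

Call a scheme \emph{admissible} if it is irreducible, $d\ge2$, both rows begin with
letters, and it is not the swap. Then some row has at least three entries. Admissibility
is preserved as long as the algorithm runs.

Let $T$ be an admissible exchange and $x\in\R^d$. Give each letter $\alpha$ the \emph{top
side} $(\lambda_\alpha,x_\alpha/\lambda_\alpha)$ and the \emph{bottom side}
$(\lambda'_\alpha,x_\alpha/\lambda'_\alpha)$. The second vector is the image of the first
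under
$$D_\alpha=\begin{pmatrix}\rho_\alpha&0\\0&1/\rho_\alpha\end{pmatrix}.$$
Give each gap a horizontal side of its own length, and put
\begin{equation}\label{k}
k=\frac12\sum_\alpha x_\alpha\Bigl(\frac1{\lambda'_\alpha}-\frac1{\lambda_\alpha}\Bigr).
\end{equation}
Draw the top sides in order starting from $(0,k)$, and the bottom sides starting from
$(0,-k)$. By~\eqref{k} the two broken lines have the same last vertex. We call $(T,x)$ a
\emph{polygon} if all other vertices of the top line lie strictly above the horizontal
axis, and all other vertices of the bottom line lie strictly below it. In particular
$k>0$. The \emph{area} is the integral over $[0,L]$ of the top line minus the bottom
line. The vectors $x$ for which $(T,x)$ is a polygon form an open cone. If it is
nonempty, we say that $T$ \emph{carries a polygon}.

Let $P$ be the last vertex, and let $P^+$ and $P^-$ precede it on the top and bottom
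lines. A top step with winner $\alpha$ acts by cutting off the triangle $P^+P^-P$ and
attaching its image under $D_\alpha$ along the bottom side of~$\alpha$. In formulas, let
$\zeta_\alpha=P-P^+$ and $\zeta=P-P^-$. The last top side becomes $\zeta_\alpha-\zeta$,
the last bottom side is deleted, and the bottom side $D_\alpha\zeta_\alpha$ is replaced by
$D_\alpha(\zeta_\alpha-\zeta)$ followed by $D_\alpha\zeta$. On first coordinates this is
Algorithm~\ref{algo}. A bottom step is symmetric.

For a function $g$ with nonzero gradient, $\delta(g)\,dz$ denotes the measure on
$\{g=0\}$ obtained by disintegrating $dz$ with respect to~$g$. On polygons we use the
measure
\begin{equation}\label{vol}
d\vol=\delta\Bigl(\sum\lambda_e-\sum\lambda'_e\Bigr)\,
\prod_{\text{top}}\frac{d\lambda_e}{\lambda_e}\,
\prod_{\text{bottom}}\frac{d\lambda'_e}{\lambda'_e}\,\prod_\alpha dx_\alpha .
\end{equation}

\section{Main results}\label{main}

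\subsection{Typical dynamics}

\begin{thm}\label{ms}
For every irreducible scheme with $d\ge3$ letters and no gaps, almost every affine
interval exchange is Morse--Smale.
\end{thm}

To find one cycle is not enough for this, since the remaining orbits might still be
complicated. Those orbits are governed by exchanges with gaps, so we prove the following
statement by induction.

\begin{thm}\label{gaps}
For every scheme other than the swap, the wild exchanges form a null set.
\end{thm}

\begin{cor}\label{null}
For every irreducible scheme with $d\ge3$ letters and no gaps, the complete exchanges
form a null set.
\end{cor}

\begin{proof}
Almost every exchange has a periodic orbit by Theorem~\ref{ms}, and a complete one has
none by Lemma~\ref{runs} below.
\end{proof}

A piecewise affine homeomorphism of $\R/\Z$ with $\ell$ break points is given by these
points and their images, in the same cyclic order. Such data form an open subset of a
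torus of dimension $2\ell$.

\begin{thm}\label{circle}
For every $\ell\ge2$, almost every orientation-preserving piecewise affine circle
homeomorphism with $\ell$ break points has a rational rotation number. Moreover, its
periodic orbits are finite in number, hyperbolic, and disjoint from the break points.
\end{thm}

The case $\ell=2$ is the theorem of Ghazouani~\cite{G1}.

\subsection{Geometry of the algorithm}

Fix the letters and the gaps of each row. There are finitely many admissible schemes with
these entries, and we consider them together.

\begin{thm}\label{cut}
The steps of the algorithm have the following properties.
\begin{enumerate}
\item A step takes polygons to polygons, and preserves $k$ and the area.
\item The resulting map on polygons is injective.
\item It preserves the measure~\eqref{vol}.
\item At every switch, $|x_\alpha|\le2\area$ for all letters~$\alpha$.
\end{enumerate}
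\end{thm}

Some exchanges carry no polygon, but a reflection repairs this.

\begin{prop}\label{exist}
Let $T$ be an admissible exchange in which both rows end with letters and some slope
differs from~$1$. Then $T$ or its mirror image carries a polygon.
\end{prop}

The next theorem says that a typical complete run cannot degenerate, however degeneration
is measured. It is the central step of the paper.

\begin{thm}\label{pack}
Let $\varphi$ be a measurable function from complete admissible exchanges to
$[0,\infty]$, finite outside a null set and invariant under rescaling of all lengths by a
common factor. Then the complete exchanges which carry a polygon, and for which
$\varphi(T^{(n)})\to\infty$ along the switches, form a null set.
\end{thm}

\section{Proofs}\label{proofs}

\subsection{Two lemmas on runs}

\begin{lemma}\label{runs}
A complete exchange has infinitely many switches and no periodic orbit. If the algorithm
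never stops on $T$ and every stage is full, then $T$ is complete.
\end{lemma}

\begin{proof}
A winner stays last in its row, so it keeps winning until a switch, and then it loses.
Hence in a complete run there are infinitely many switches and every letter loses
infinitely often. The lengths of all words $u_n(\beta)$ therefore tend to infinity. A
period of $T$ is at least the length of one of these words for each~$n$, so there is no
periodic orbit.

For the second claim, let $X$ be the set of letters which win finitely often. Passing to
a later stage, assume that they never win, and let $\alpha\in X$. Then $\alpha$ occurs
once in $u_n(\alpha)$ and in no other word. Also, an iterate of $T$ maps the top interval
of $\alpha$ at stage $n$ onto the whole original interval $I_\alpha$. So two visits of an
infinite orbit to $I_\alpha$ are at least $|u_n(\alpha)|$ apart in time. As $T$ is full,
$|u_n(\alpha)|$ is bounded, and $\alpha$ loses only finitely often.

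We may thus assume that no letter of $X$ is ever last in a row. The entries to the left
of $\alpha\in X$ then stay there, so we may also assume that their number in each row is
constant. Suppose that a letter $\beta\notin X$ lies to the left of $\alpha$ in one row.
It can win only as the last entry of the other row. When it does, the loser is inserted
to the left of $\alpha$, a contradiction. Hence $X$ is a proper common prefix, and so it
is empty.
\end{proof}

In an admissible exchange, the left neighbor of a gap is a letter. The \emph{ratio} $r$
of the gap is its length divided by the length of this neighbor in the same row.

\begin{lemma}\label{ratio}
Let $T$ be complete and admissible, and fix a gap. Its ratio is nondecreasing along the
sequence formed by $T$ and the switches, and its limit $r_\infty\in(0,\infty]$ is strictly
larger than $r(T)$.
\end{lemma}

\begin{proof}
By symmetry, let the gap $f$ be in the top row, with left neighbor~$\beta$. In a step
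which $f$ does not lose, the neighbor and the ratio change only if $\beta$ wins. In that
case the new neighbor is a proper part of $I_\beta$, and $r$ increases strictly.

Now let $f$ lose to $\alpha$. Then $\alpha\ne\beta$, and $\beta$ becomes last in the top
row. The new ratio is $\lambda_f/\lambda'_\alpha$, where $\lambda_f$ is the old length
and $\lambda'_\alpha$ the new one. If the next step is a top step, then
$\lambda'_\alpha<\lambda_\beta$, so $r$ has increased strictly. Otherwise this stage is
not a switch, and we skip it. The next step puts $\beta$ between $\alpha$ and $f$, with
both $\lambda_\beta$ and $\lambda_f$ divided by $\rho_\alpha$, and this restores the old
neighbor and the old ratio.

So $r$ is nondecreasing along the stages not skipped. If it were constant, $\beta$ would
never win.
\end{proof}

\subsection{Proof of Theorem~\ref{cut}}

By symmetry, consider a top step with winner $\alpha$ and loser~$f$.

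\medskip

(1) The vector $\zeta_\alpha-\zeta=P^--P^+$ points downward, and so does its image under
$D_\alpha$. Hence the new vertex of the bottom line is lower than the vertex before it,
and lies below the axis. All other vertices are old ones, and the starting points have
not moved. The two triangles have the same signed area because $\det D_\alpha=1$.

\medskip

(2) The new last vertex is $P^-$. So the last vertex lies below the axis after a top step
and above it after a bottom step. The new polygon thus determines the type of the step.
The winner ends the corresponding row, and the loser follows the winner in the other row.
These data allow us to undo the step.

\medskip

(3) The factor of~\eqref{vol} belonging to a letter $\beta$ is
$d\lambda_\beta\,d\lambda'_\beta\,dx_\beta/(\lambda_\beta\lambda'_\beta)$. It equals
$d\omega_\beta$ times the planar Lebesgue measure of the top side, and also
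$d\omega_\beta$ times that of the bottom side. If $f$ is a letter, the step is
$$(\omega_\alpha,\,\zeta_\alpha,\,\omega_f,\,\zeta)\longmapsto
(\omega_\alpha,\,\zeta_\alpha-\zeta,\,\omega_f+\omega_\alpha,\,D_\alpha\zeta),$$
which has Jacobian~$1$. If $f$ is a gap, the step shifts $\zeta_\alpha$ and multiplies
$\lambda'_f$ by $\rho_\alpha$, which preserves $d\lambda'_f/\lambda'_f$. These formulas
make sense for rows of unequal total length, and they preserve the difference of the
totals. So the factor $\delta$ is preserved too.

\medskip

(4) At a switch following a top step, the rows end with distinct letters $\alpha,\beta$
such that $\lambda_\alpha<\lambda'_\beta$, and the last vertex has height $y<0$. Expand
twice the area by the trapezoid rule. The last vertex contributes
$y(\lambda_\alpha-\lambda'_\beta)>0$, and all other terms are positive. Every letter has
a side which is not last. If this side has width $a$ and its ends have heights $y_1,y_2$,
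then $|x|=a|y_2-y_1|\le a(|y_1|+|y_2|)\le2\area$ for this letter.\qed

\subsection{Proof of Proposition~\ref{exist}}

Put $\tau_\alpha=x_\alpha/\lambda_\alpha$. Let $p_i$ be the sum of $\tau_\alpha$ over the
first $i$ letters of the top row, and $q_j$ the sum of $\tau_\alpha/\rho_\alpha$ over the
first $j$ letters of the bottom row. Then $2k=q_d-p_d$. The vertices other than the last
have heights $k+p_i$ and $-k+q_j$, where $0\le i,j<d$. So we get a polygon from any
solution of
$$p_i>0,\quad -q_j>0\quad(1\le i,j<d),\qquad q_d-p_d>0.$$
By Gordan's theorem~\cite[\S7.8]{S}, finitely many linear forms are simultaneously
positive somewhere unless a nontrivial nonnegative combination of them vanishes. So if
$T$ carries no polygon, then
$$\sum a_ip_i-\sum b_jq_j+c\,(q_d-p_d)=0$$
for some $a_i,b_j,c\ge0$, not all zero. If $\alpha$ is the $i$-th letter of the top row
and the $j$-th of the bottom row, put $U_\alpha=c-\sum_{l\ge i}a_l$ and
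$V_\alpha=c-\sum_{l\ge j}b_l$. The coefficient of $\tau_\alpha$ gives
$V_\alpha=\rho_\alpha U_\alpha$. Here $U$ is nondecreasing along the top row, $V$ is
nondecreasing along the bottom row, and both end with~$c$.

The letters with $U_\alpha<0$ form a proper common prefix, so there are none. Thus $c>0$,
as otherwise all coefficients vanish. The letters with $U_\alpha=0$ now form a proper
common prefix, so $U$ and $V$ are positive.

If the mirror image carries no polygon either, then also
$V'_\alpha=\rho_\alpha U'_\alpha$, where $U',V'$ are positive and nonincreasing along the
respective rows. The function $U/U'=V/V'$ is nondecreasing along both rows. Its sublevel
sets are common prefixes, so it is constant. Then $U$ and $V$ are constant, both
equal~$c$, and all slopes equal~$1$. This contradicts the assumption.\qed

\subsection{Proof of Theorem~\ref{pack}}

Divide all lengths by $L$, and denote the results by $\hat\lambda_e,\hat\lambda'_e$. They
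range over a product of two simplices, on which we put the measure
$$d\sigma=\delta\Bigl(\sum\hat\lambda_e-1\Bigr)\,\delta\Bigl(\sum\hat\lambda'_e-1\Bigr)
\prod\frac{d\hat\lambda_e}{\hat\lambda_e}\prod\frac{d\hat\lambda'_e}{\hat\lambda'_e}.$$
Then $d\vol=L^{-2}\,dL\,d\sigma\,dx$. With $\alpha$ ranging over letters, define
$$m=\min_\alpha\,\min(\hat\lambda_\alpha,\hat\lambda'_\alpha)\le\frac12,\qquad
v=\max_\alpha\,\Bigl|\frac1{\hat\lambda'_\alpha}-\frac1{\hat\lambda_\alpha}\Bigr|.$$
For $0<c<1$, let $E_c$ be the set on which every gap has normalized length at least~$cm$.

\begin{lemma}\label{int}
For every admissible scheme, $\displaystyle\int_{E_c}\frac{\log(1/m)}{v}\,d\sigma<\infty$.
\end{lemma}

\begin{proof}
Let $K$ be the total number of entries in both rows. Constants $C$ depend only on $K$
and~$c$. For $j\ge1$, let $F_j\subset E_c$ be the part where $2^{-j-1}<m\le2^{-j}$. We
claim that
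\begin{equation}\label{three-bounds}
\sigma\bigl(F_j\cap\{v\le t\}\bigr)\le
C\min\bigl(j^K,\ j^K2^{-j}t,\ 2^{Kj}t^2\bigr).
\end{equation}
Split $F_j$ according to the longest entry of each row and to the entry at which $m$ is
attained. Eliminate the two longest entries. Then $\sigma$ is at most $C$ times the
Lebesgue measure in the logarithms of the other lengths, and each logarithm lies in an
interval of length at most~$Cj$. This gives the first bound.

Since $d\ge2$, the length $a=m$ is among the remaining variables. Fix the other row. The
condition $v\le t$ confines $1/a$ to an interval of length~$2t$. As $da/a=a\,|d(1/a)|$
and $a\le2^{-j}$, we get the second bound.

Finally, the density of $\sigma$ on $F_j$ is at most $C2^{Kj}$, and $v\le t$ implies
$|\hat\lambda_\alpha-\hat\lambda'_\alpha|\le t$ for all~$\alpha$. Some row has at least
three entries, so the lengths of two letters are independent coordinates on its simplex.
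This gives the third bound.

Now $\int_{F_j}d\sigma/v=\int_0^\infty\sigma(F_j\cap\{v\le t\})\,t^{-2}dt$. Use the third
bound of~\eqref{three-bounds} for $t<2^{-(K+1)j}$, the first for $t>2^j$, and the second
in between. The result is at most $Cj^{K+1}2^{-j}$. Multiplying by $j+1$ and summing
over~$j$ proves the lemma.
\end{proof}

Suppose that the set in Theorem~\ref{pack} has positive measure. It is invariant under
rescaling, and the polygons over each of its points form a nonempty open cone. So there
are $c,L_0\in(0,1)$ and a set $Y$ of polygons over it, with $\vol Y>0$, on which
$$\area\le1,\qquad k\le1,\qquad L(T^{(1)})<L_0<L(T)\le1,$$
and all gaps have ratio at least~$c$. Let $Y_n$ be the image of $Y$ after $n$ steps. Since
$L$ decreases, $Y_n\cap Y=\varnothing$ for $n\ge1$. By Theorem~\ref{cut}(2), all the
$Y_n$ are pairwise disjoint.

Fix $N$. For a polygon in $Y$ and $t>0$, let $S_t$ be the sum of $\log(1/m)$ over those
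switches of its run at which $L\ge e^{-t}$ and $\varphi>N$. We estimate $S_t$ from both
sides.

Between two consecutive switches the winner is the same, and the other letters of the row
which it ends keep their lengths. So $L$ is multiplied by a factor of at least $m$, where
$m$ is taken at the earlier switch. Consequently, the sum of $\log(1/m)$ over all
switches with $L\ge e^{-t}$ is at least $t-O(1)$. This includes the case where $L$ never
falls below $e^{-t}$, since then the sum is infinite. Only finitely many switches have
$\varphi\le N$. Hence
\begin{equation}\label{lower}
\liminf_{t\to\infty}S_t/t\ge1\qquad\text{at every point of }Y.
\end{equation}

On the other hand, by Theorem~\ref{cut} and Lemma~\ref{ratio}, every switch has
$|x_\alpha|\le2$, $0<k\le1$, and normalized lengths in $E_c$. For fixed lengths,
formula~\eqref{k} shows that such vectors $x$ have measure at most $4^{d-1}\cdot2L/v$.
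The sets $Y_n$ are disjoint and the steps preserve volume. Therefore
$$\int_YS_t\,d\vol\ \le\ 4^d\int_{e^{-t}}^1\frac{dL}{L}\cdot J_N\ =\ 4^d\,t\,J_N,
\qquad J_N=\sum\int_{E_c\cap\{\varphi>N\}}\frac{\log(1/m)}v\,d\sigma,$$
where the sum is over the finitely many schemes. By~\eqref{lower} and Fatou's lemma,
$\vol Y\le4^dJ_N$. But $J_N\to0$ as $N\to\infty$, by Lemma~\ref{int} and dominated
convergence. This is a contradiction.\qed

\subsection{Exchanges with fixed slopes}\label{fixed}

In this subsection the scheme is irreducible, has $d\ge2$ letters, and has no gaps. The
exchanges with slopes $\rho$ form the cone
$$\mathcal S_\rho=\{\lambda\in\R_+^d\colon g=0\},\qquad
g=\sum_\alpha(\rho_\alpha-1)\lambda_\alpha ,$$
where $\R_+=(0,\infty)$. The measure $\nu=\delta(g)\,d\omega\,d\lambda$ has the same null
sets as the Lebesgue measure on exchanges. So a measurable set is null if it meets almost
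every $\mathcal S_\rho$ in a null set.

Let $\alpha$ win against $\beta$. The old top lengths $\lambda$ are expressed through the
new ones $\xi$ by
\begin{equation}\label{linear}
\lambda_\alpha=\xi_\alpha+\rho_\beta\xi_\beta\ \ \text{(top step)},\qquad
\lambda_\alpha=\xi_\alpha+\xi_\beta,\ \ \lambda_\beta=\rho_\alpha\xi_\beta\ \
\text{(bottom step)},
\end{equation}
all other coordinates being equal. The new slope of $\beta$ is $\rho_\alpha\rho_\beta$.
These substitutions preserve $g$, and every positive $\xi$ with $g=0$ comes from a step
of the given type. Call a finite sequence $\gamma$ of step types a \emph{path}. It
determines the final scheme, the final words $u(\beta)$, and the final slopes
$\rho^\gamma$ in terms of~$\rho$. By induction, the points of $\mathcal S_\rho$ whose run
begins with $\gamma$ form the cone $M\mathcal S_{\rho^\gamma}$, where the invertible
matrix $M=M_\gamma(\omega)$ has entries
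\begin{equation}\label{matrix}
M_{\alpha\beta}=\sum_{p\colon\ p\alpha\text{ is a prefix of }u(\beta)}e^{\omega(p)} .
\end{equation}

Call $\rho$ \emph{generic} if $\mathcal S_\rho\neq\varnothing$ and the $\rho_\alpha$ are
algebraically independent over~$\Q$. Almost every exchange has generic slopes, and then
no $T_u$ with $u$ nonempty has slope~$1$.

\begin{lemma}\label{forms}
Let $\rho$ be generic, let $u$ be a word, and let $z,z'$ be endpoints of intervals, viewed
as functions of~$\lambda$. Assume either that $z=z'$ and $u$ is nonempty, or that $z$ and
$z'$ are interior endpoints of the bottom and top rows, respectively. Then the linear
form $T_u(z)-z'$ does not vanish identically on $\mathcal S_\rho$.
\end{lemma}

\begin{proof}
Write the form as $\sum c_\alpha(\rho)\lambda_\alpha$, with integer polynomials
$c_\alpha$. If it vanishes on $\mathcal S_\rho$, then
$c_\alpha(\rho)(\rho_\beta-1)=c_\beta(\rho)(\rho_\alpha-1)$ for all $\alpha,\beta$. These
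are polynomial identities because $\rho$ is generic, and they imply $c_\alpha(\one)=0$,
where $\one=(1,\ldots,1)$.

Now put $\rho=\one$, and formally let $\lambda_\alpha$ be the position of $\alpha$ in the
bottom row minus its position in the top row. By irreducibility, the interior endpoints
of the top row become positive, and those of the bottom row become negative. So every
$T_\alpha$ becomes a translation by a negative number, and $T_u(z)-z'<0$. This
contradicts $c_\alpha(\one)=0$.
\end{proof}

\begin{lemma}\label{trap}
If $d\ge3$ and $\rho$ is generic, then the exchanges with a periodic orbit form a
nonempty open subset of $\mathcal S_\rho$.
\end{lemma}

\begin{proof}
A periodic orbit lies in open intervals and has multiplier different from~$1$. So it
survives small changes of $\lambda$ in the closure of $\mathcal S_\rho$. It thus suffices
to find one, and we may give some letters length zero.

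Join two letters by an edge if the rows order them differently. This graph is connected.
Indeed, a letter which lies between the ends of an edge in the top row is joined to one
of them, so the component of the first letter is a common prefix. As
$\mathcal S_\rho\ne\varnothing$, some edge joins a slope larger than $1$ to a slope
smaller than~$1$. Add a third letter joined to this edge, and discard the rest. This
reduces the lemma to $d=3$.

With top row $\sA\sB\sC$, the bottom row is $\sC\sA\sB$, $\sB\sC\sA$ or $\sC\sB\sA$. In
the third case the two last lengths do not agree identically on $\mathcal S_\rho$, and
one step leads to one of the first two cases, up to renaming. The new slopes are generic,
and by~\eqref{linear} every exchange with these slopes arises in this way. The second
case turns into the first on replacing $T$ by $T^{-1}$. So let the bottom row be
$\sC\sA\sB$, and let $L=1$.

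The closure of this set of exchanges is a segment of circle homeomorphisms. Lift them to
$\R$ by $F=T$ on $I_\sA\cup I_\sB$ and $F=T+1$ on $I_\sC$. At each end of the segment one
letter has length zero, and the two letters are different. By Example~\ref{swap}, the
rotation numbers at the ends are two of the three distinct numbers
$$0,\qquad \omega_\sA/(\omega_\sA-\omega_\sC),\qquad \omega_\sB/(\omega_\sB-\omega_\sC).$$
Choose $p/q$ strictly between them. The function $G(z)=F^q(z)-z-p$ is negative everywhere
at one end and positive everywhere at the other. It never vanishes identically, since
$F^q$ has no piece of slope~$1$. The parameters with $G\le0$ and those with $G\ge0$ form
disjoint nonempty closed sets. Hence $G$ changes sign, and so has a zero, for an open
interval of parameters. By Lemma~\ref{forms}, the resulting periodic orbit avoids the
endpoints for all but countably many of them.
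\end{proof}

\subsection{Proof of Theorem~\ref{gaps}}

We first apply Theorem~\ref{pack}.

\begin{prop}\label{key}
For every admissible scheme, the complete exchanges which carry a polygon form a null
set.
\end{prop}

\begin{proof}
It suffices to find $\varphi$ as in Theorem~\ref{pack} which tends to infinity along the
switches of almost every complete run. If there is a gap, take
$\varphi=r+1/(r_\infty-r)$. By Lemma~\ref{ratio} it is finite, and it tends to infinity
along the switches whether $r_\infty$ is finite or not.

Now assume that there are no gaps, so that $d\ge3$. For a given scheme, let
$\theta_N(\rho)$ be the proportion of $\mathcal S_\rho\cap\{L\le1\}$ on which the run
finishes at most $N$ rounds. Let $\psi(T)$ be the least positive integer $N$ such that
$$\min_\alpha\lambda_\alpha\ge L/N\qquad\text{and}\qquad\theta_N(\rho)\ge1/N .$$
Both conditions persist when $N$ grows. By Lemmas~\ref{runs} and~\ref{trap}, $\psi$ is
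finite almost everywhere. We claim that $\psi\to\infty$ along the ends of rounds, for
almost every complete~$T$.

Fix $N$ and a generic $\rho$, and consider the initial lengths
$\lambda\in\mathcal S_\rho$ with $L\le1$. Let $\gamma$ be a path whose last step finishes
its $n$-th round, and write $\lambda=M\xi$ as in Subsection~\ref{fixed}. Then
$L=\sum h_\beta\xi_\beta$ with $h_\beta>0$. Put $H=\max h_\beta$ and
$|\xi|=\sum\xi_\beta$. If $\psi\le N$ at the end of $\gamma$ for some such $\lambda$, then
$\theta_N(\rho^\gamma)\ge1/N$, and every such $\lambda$ satisfies $|\xi|\le N/H$.
Conversely, $|\xi|\le1/H$ implies $L\le1$, and a proportion $\theta_N(\rho^\gamma)$ of
these $\xi$ finish at most $N$ further rounds. Since $M$ is linear and the cones have
dimension $d-1$, we get
$$\bigl|\{\psi\le N\text{ at the end of round }n\}\bigr|\ \le\
N^d\,\bigl|\{\text{the number of rounds is in }[n,n+N]\}\bigr|$$
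for the measures of these subsets of $M\mathcal S_{\rho^\gamma}\cap\{L\le1\}$. For
fixed~$n$ the cones of different paths $\gamma$ are disjoint. So the right sides, summed
over $\gamma$ and $n$, total at most $N^d(N+1)\,|\mathcal S_\rho\cap\{L\le1\}|$. The
Borel--Cantelli lemma proves the claim.

Let $\varphi(T)$ be the maximum of $\psi$ over the stages of the first round of~$T$. It
is finite almost everywhere. The first round of $T^{(j)}$ contains the end of some round
of $T$, at a stage later than~$j$. So the claim gives $\varphi(T^{(j)})\to\infty$.
\end{proof}

We prove Theorem~\ref{gaps} by induction on $d$ and, for fixed $d$, on the number of gaps.
The case $d=1$ is trivial. Let $d\ge2$, and consider all schemes of the given size other
than the swap.

Turn one letter into a gap in each row, and merge adjacent gaps. On lengths this is a
surjective linear map between the two hyperplanes. The new scheme has gaps, so it is not
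the swap. By induction, for almost every $T$, each itinerary which eventually omits a
letter is eventually periodic. In other words, \emph{almost every wild exchange is full}.

A full exchange is irreducible. Indeed, let a nonempty proper common prefix $X$ end at
the point $z$ in the top row and at $z'$ in the bottom row. If $z'\le z$, then no
itinerary passes from $X$ to its complement. If $z'>z$, then none passes from the
complement to~$X$.

Next we list the ways in which the algorithm can stop on a wild exchange. The two last
lengths may be equal, which happens on a null set. A last gap may be longer than a last
letter. Then that letter can appear in an itinerary only at time~$0$, so the exchange is
not full. Both rows may end with gaps. Then we shorten both by the smaller length, which
removes one gap. Finally, a step may make two gaps adjacent, and then we merge them. The
last two operations are surjective linear maps which keep the dynamics, lower the number
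of gaps, and leave at least one gap. By induction, these cases also concern only a null
set of wild exchanges.

All stages of a wild exchange are wild. So for almost every wild $T$ the algorithm never
stops and all stages are full. By Lemma~\ref{runs}, \emph{almost every wild exchange is
complete}.

If exactly one row of a complete exchange ends with a gap, this gap loses the first step.
It is inserted after a letter which is not the last letter of its row. Both rows then end
with letters, and the first entries are unchanged. Applying this to $T$, and then to the
mirror image of the result, we reduce the theorem to schemes whose rows begin and end
with letters. For these, the wild exchanges which carry a polygon form a null set by
Proposition~\ref{key}. So do their mirror images. By Proposition~\ref{exist}, every other
wild exchange has all slopes equal to~$1$, and this is again a null set.\qed

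\subsection{Proof of Theorem~\ref{ms}}

By Theorem~\ref{gaps} and Lemma~\ref{forms}, for almost every $T$ both $T$ and $T^{-1}$
have generic slopes, are not wild, and satisfy none of the equations $T_u(z)=z'$ of that
lemma. This gives property~(iii). It also shows that periodic orbits avoid the endpoints
and have multipliers different from~$1$.

A forward orbit meets each endpoint at most once. So some point $z$ on it has a periodic
itinerary $uuu\cdots$. The sequence $T_u^n(z)$ is bounded, and $T_u$ has slope different
from~$1$. Hence the sequence converges to the fixed point $z_*$ of $T_u$. The images of
$z_*$ under the prefixes of $u$ lie in the closures of the corresponding intervals. None
of them is an endpoint, since each is fixed by a cyclic shift of~$u$. So $z_*$ is
periodic. The same applies to $T^{-1}$, which proves~(ii).

Consider an attracting periodic orbit with word~$u$. The points which follow the word $u$
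form an open interval, and $T_u$ contracts this interval into itself. Its left end is
sent by a prefix of $u$ to the left end of some $I_\alpha$. Thus the orbit attracts all
points of $I_\alpha$ near that end. So there are at most $d$ attracting orbits and, by
the same argument for $T^{-1}$, at most $d$ repelling ones. This proves~(i).\qed

\section{Application: circle homeomorphisms}\label{appl}

Here we prove Theorem~\ref{circle}. Conjugate by a rotation to put one break point at~$0$.
Outside a null set, the preimage of $0$ is not a break point. Cutting there gives an
irreducible affine interval exchange with $d=\ell+1\ge3$ letters. The two pieces
$\sA,\sB$ made by the cut are adjacent in the top row, and they are respectively last and
first in the bottom row. Up to scale, this identifies the homeomorphisms smoothly with
the exchanges satisfying $\omega_\sA=\omega_\sB$, for finitely many schemes. Write
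$$\nu=\int\nu_t\,dt,\qquad
\nu_t=\delta(g)\,\delta(\omega_\sA-\omega_\sB-t)\,d\omega\,d\lambda .$$
We must transfer Corollary~\ref{null} from $\nu$ to $\nu_0$. To do so we change $\omega$
by the translation vector of an ordinary interval exchange, whose sums along orbits are
bounded. This is the classical mechanism behind Example~\ref{swap}.

Let $Z_\gamma$ be the set of exchanges whose run begins with the path~$\gamma$. Let $K_R$
be the compact set where all $|\omega_\alpha|$ and $|\log\lambda_\alpha|$ are at most~$R$.

\begin{lemma}\label{transfer}
For every path $\gamma$ and $0\le t\le1$, we have
$$\nu_0(Z_\gamma\cap K_R)\le e^{3d+1}\,\nu_t(Z_\gamma\cap K_{R+d+1}).$$
Moreover, for $\nu_0$-almost every exchange the algorithm never stops.
\end{lemma}

\begin{proof}
Let $u(\beta)$ be the final words of $\gamma$, and put $q_\beta=|u(\beta)|$ and
$Q=\sum q_\beta$. Take the exchange in $Z_\gamma$ with all slopes $1$ and all final
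lengths $1/Q$. By~\eqref{matrix} it has $L=1$. Let $w_\alpha$ be the amount by which it
translates $I_\alpha$. Then $w_\sA-w_\sB=1$. Sums of $w$ along orbits are displacements,
so
$$|w(p)|\le1\ \text{ for every factor $p$ of a word }u(\beta),\qquad
|w(u(\beta))|\le d/Q .$$

By~\eqref{linear}, $\Lambda(\omega)=\log\det M_\gamma(\omega)$ is the sum, over the bottom
steps, of $\omega$ evaluated on the current word of the winner. In particular $\Lambda$
is linear. Each step adds the length of that word to the total length of all words, so
$0\le\Lambda(\one)\le Q$. Next consider the sum of the left ends of the top intervals in
the run of our exchange with slopes~$1$. It stays in $[0,d]$. A top step does not change
it, and a bottom step lowers it by the translation of the winner. Hence
$|\Lambda(w)|\le d$.

Write $\omega=\eta+s\one+tw$ with $\eta_\sA=\eta_\sB=0$, and $\lambda=M_\gamma(\omega)\xi$.
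Then $d\omega=d\eta\,ds\,dt$, and
$$g=\sum_\beta\bigl(e^{\omega(u(\beta))}-1\bigr)\xi_\beta$$
increases strictly with $s$ and vanishes at exactly one value $s=s(t,\eta,\xi)$. So for
each $t$ the pairs $(\eta,\xi)\in\R^{d-2}\times\R_+^d$ are coordinates on the
corresponding slice of $Z_\gamma$, and
\begin{equation}\label{density}
d\nu_t=\frac{e^{\Lambda(\omega)}\,d\eta\,d\xi}
{\sum_\beta q_\beta\,e^{\omega(u(\beta))}\,\xi_\beta}.
\end{equation}
Fix $(\eta,\xi)$ and move from $0$ to~$t$. Since $q_\beta\ge1$ and
$|w(u(\beta))|\le d/Q$, the value of $s$ changes by at most $d/Q$. So $\omega(p)$ changes
by at most $d+1$ for every factor $p$, and $\Lambda(\omega)$ changes by at most~$2d$.
By~\eqref{matrix}, each $\log\lambda_\alpha$ changes by at most $d+1$. The
density~\eqref{density} changes by a factor of at most $e^{3d+1}$, which proves the
inequality.

At $t=0$, equality of the two last lengths after $\gamma$ is a real analytic equation in
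$(\eta,\xi)$. For $\eta=0$ it reads $\xi_\alpha=\xi_\beta$ with $\alpha\ne\beta$. So it
does not hold identically, and it defines a null set.
\end{proof}

Let $W_n$ be the set of exchanges which finish at least $n$ rounds. It is a disjoint
union of sets $Z_\gamma$. Summing the inequality of Lemma~\ref{transfer} and integrating
over~$t$, we obtain
$$\nu_0(W_n\cap K_R)\le e^{3d+1}\,\nu(W_n\cap K_{R+d+1}).$$
The measure $\nu$ is finite on compact sets, so the right side tends to $0$ by
Corollary~\ref{null}. Hence the complete exchanges form a $\nu_0$-null set.

Denjoy's theorem holds for piecewise affine circle homeomorphisms: if the rotation number
is irrational, then all orbits are dense~\cite[Chapter~VI]{H}. In that case every stage
is full. If in addition the algorithm never stops, the exchange is complete by
Lemma~\ref{runs}. So the rotation number is rational almost everywhere.

For almost all parameters no product of slopes equals~$1$. Also, in each family of lifts
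$F+a$, $a\in\R$, a given break point is periodic for only countably many~$a$, because all
iterates increase strictly with~$a$. So for almost every homeomorphism the periodic
orbits are hyperbolic and avoid the break points. They have a common period, and
therefore they are finite in number. This proves Theorem~\ref{circle}.\qed

\section{Final remarks}\label{final}

\subsection{}
Theorem~\ref{ms} holds for almost every vector of slopes, but not for every one. Cutting
an interval of Example~\ref{swap} in two gives whole cones $\mathcal S_\rho$ with $d=3$
and no periodic orbits. It would be interesting to describe all exceptional slopes. In
particular, we do not prove the stronger statement that almost every direction is
Morse--Smale on \emph{each} dilation surface which is not a translation surface
(cf.~\cite{G2}). Our volume bound integrates over the slopes, and Section~\ref{appl}
removes only one of these integrations.

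\subsection{}
Apart from the vertical side, our polygons glue to flat surfaces with a Lorentzian metric
and conical singularities. The link between the lightlike foliations of singular
Lorentzian surfaces and piecewise defined circle maps appears, in constant nonzero
curvature, in the work of Mion-Mouton~\cite{MM}. Lemma~\ref{int} plays the role of the
finiteness theorems in~\cite{M,V,Z}.

\subsection{}
The proof gives no rate. We do not know whether the wild exchanges have Hausdorff
dimension smaller than that of the parameter space, or how the periods of a random
exchange are distributed.

\subsection{}
For maps with slopes $1$ which need not be injective, the analogous question is the
Boshernitzan--Kornfeld conjecture; see~\cite{AFHS} for double rotations and~\cite{DSS}
for the topological version. Our polygons require injectivity and say nothing about that
question.

\end{document}
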